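\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lem}[teo]{Lemma}
\newtheorem{cor}[teo]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[teo]{Definition}
\newtheorem{oss}[teo]{Remark}
\newtheorem{example}[teo]{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\W}{\mathbf W}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\e}{\varepsilon}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\diag}{\operatorname{diag}}

\title{A Sharp Osgood Condition for Pathwise Viscosity Solutions to Equations with Noise Depending on the Unknown and its Gradient}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{quote}\small
ABSTRACT. - We study fully nonlinear, possibly degenerate, parabolic equations driven by a noise whose coefficients are nonlinear in both the unknown and its gradient. By a change of the unknown and an argument of Osgood type, we prove comparison, global existence and convergence of smooth approximations, under an integral condition on the modulus of continuity $\omega$ of the periodic initial datum. For Brownian noise the condition is $\int_0 dr/\omega(r)=\infty$. It is sharp: there is an equation with a smooth, compactly supported Hamiltonian which loses uniqueness whenever the integral converges. In particular the problem is ill posed for continuous, and even for H\"older continuous, data.
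\end{quote}

\section{Introduction}

This paper determines how regular the initial datum must be for the equation
\begin{equation}\label{E}
du=F(x,t,u,\nabla u,\nabla^2u)\,dt+\sum_{i=1}^m H^i(x,u,\nabla u)\circ dW^i
\end{equation}
to be well posed in $\R^N\times[0,T]$. The unknown $u$ is real valued and periodic in $x$. The operator $F$ is of Bellman--Isaacs type, possibly degenerate or zero. The Hamiltonians $H^i$ are smooth and $W$ is a geometric rough path, for instance a Brownian motion in the Stratonovich sense.

Equation (\ref{E}) is the general object of the theory of pathwise viscosity solutions of P.-L. Lions and P.E. Souganidis, see \cite[(0.1)]{So}. Comparison has been proved in two situations. In the first the $H^i$ do not depend on $u$: see \cite{LS1,LS2,LS4} for Hamiltonians $H^i(\nabla u)$, and \cite{FGLS,Se,So} for several classes which depend also on $x$. In the second the $H^i$ are affine in the gradient, so that the noise can be removed by a change of variables \cite{LS3,BM,CFO}. The natural data in these theories are the bounded uniformly continuous functions. For Hamiltonians which depend on $u$ and are nonlinear in $\nabla u$, the closest work is that of R. Buckdahn, C. Keller, J. Ma and J. Zhang \cite{BKMZ}. They obtain local classical solutions and a partial comparison principle, while their full comparison and global existence theorems require $H^i$ to be affine in the gradient. To our knowledge, well-posedness in the remaining case has been open even for smooth data and $F=0$.

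The answer turns out to depend on the modulus of continuity $\omega$ of the datum. For Brownian noise, and moduli which are regular in the sense of Definition \ref{MOD}, we prove the following.
\begin{itemize}
\item If $\int_0^1dr/\omega(r)=\infty$, then comparison holds, there is a unique global solution, and it is the limit of the solutions driven by smooth approximations of the noise (Theorems \ref{CP} and \ref{BROWN}). This covers Lipschitz and log-Lipschitz data. No convexity or commutation of the $H^i$ is required.
\item If $\int_0^1dr/\omega(r)<\infty$, then an equation $du=g(u)k(u_x)\circ dB$, with fixed $g,k\in C_c^\infty(\R)$, has infinitely many solutions from one datum with modulus $C\omega$ (Theorem \ref{NON}).
\end{itemize}
Two of the solutions in the second statement are uniform limits of ordinary viscosity solutions. So the loss of uniqueness cannot be cured by another stable notion of solution.

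Our method comes from the comparison theorem of M. Papi \cite{P} for deterministic equations with quadratic growth in the gradient. His proof has two steps. First, as in \cite{LS3}, an increasing change of the unknown makes the coefficient of the quadratic term monotone. Then Osgood's criterion is applied to the largest gap $\vartheta(t)$ between a subsolution and a supersolution. (An existence result for stochastic equations is announced in \cite{P}, but none is stated there.)

In (\ref{E}) no change of the unknown removes the noise, and $F$ has no quadratic term. However, the noise deforms the penalization used in the doubling of variables, and this creates a quadratic error. We change the unknown in order to produce a monotone quadratic term which absorbs it. We then find that, at slope $L$, Brownian noise amplifies the gap at a rate of order $L$. The relevant slope for a gap $\vartheta$ is $\vartheta/\omega^{-1}(\vartheta)$, which leads to a discrete form of
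\begin{equation}\label{ODE}
\vartheta'\le C\,\vartheta^2/\omega^{-1}(\vartheta).
\end{equation}
Osgood's criterion for (\ref{ODE}) is exactly $\int_0dr/\omega(r)=\infty$.

We also borrow three other ideas. Test functions transported by the characteristics, and convolutions with them, are due to Lions and Souganidis \cite{LS1,LS4}; see also \cite{GS}. Treating $u$ as an additional space variable is the level set device of \cite{GiS}. That a nonconvex Hamiltonian can accumulate the oscillations of the path was observed by P. Gassiat \cite{G}, in connection with the speed of propagation.

Section \ref{MODEL} contains the assumptions and the characteristics. Section \ref{COMP} proves comparison and existence for general rough paths. Section \ref{APPL} treats Brownian noise and gives the counterexample.

\section{The Stochastic Model}\label{MODEL}

All coefficients, data and solutions are $\mathbb Z^N$-periodic in $x$. We set $\jp p=(1+|p|^2)^{1/2}$, and $X[e]=Xe\cdot e$ for a symmetric matrix $X$. A smooth function $h(x,u,p)$ is \emph{of order zero} if
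\[
|\nabla^j_{x,u}\nabla^k_ph|\le C_{jk}\jp p^{-k}\qquad\text{for all } j,k\ge0 .
\]
We make the following assumptions.

\begin{description}
\item[$(\mathbf H_1)$] The operator is
\[
F(x,t,u,p,X)=\inf\sup\big\{\operatorname{tr}(\sigma\sigma^\top(x,t)X)+\mu(x,t)\cdot p+f(x,t,u)\big\},
\]
where the infimum and the supremum run over two indices, which we omit. The $N\times d$ matrices $\sigma$, the vectors $\mu$ and the functions $f$ are bounded, Lipschitz in $(x,u)$ and continuous in $t$, uniformly in all variables and indices.
\item[$(\mathbf H_2)$] For each $i$, the functions $\partial_uH^i$, $\nabla_pH^i$ and $H^i-p\cdot\nabla_pH^i$ are of order zero.
\item[$(\mathbf H_3)$] $\W$ is a geometric $\mathfrak p$-rough path for some $\mathfrak p\geq1$, that is, a limit of lifts of smooth paths in the $\mathfrak p$-variation metric. Let $\|\W\|_{s,t}$ be its homogeneous $\mathfrak p$-variation norm on $[s,t]$. There are $\nu\ge1$ and $K$ such that, for $0<\delta\le1$, every interval of length at most $\delta^\nu$ can be divided into at most $K/\delta$ intervals $[s,t]$ with $\|\W\|_{s,t}\le\delta$.
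\end{description}

An $\alpha$-H\"older geometric rough path, $\alpha\le1/2$, satisfies $(\mathbf H_3)$ with $\nu=1/\alpha-1$. We shall see that Brownian motion satisfies it with $\nu=1$. Convergence of paths always means convergence of their lifts in the $\mathfrak p$-variation metric.

We use two known facts. First, if $W$ is smooth, the theory of \cite{CIL} applies to (\ref{E}): comparison holds, every continuous datum has a unique viscosity solution, and this solution is Lipschitz in $x$ if the datum is. The Lipschitz constant obtained in this way depends on $\dot W$. We call these \emph{ordinary} solutions.

Second, let $V_i$ be vector fields which are bounded with all their derivatives. Then $dY=\sum V_i(Y)\circ dW^i$ generates a flow $\phi_{s,t}$ of smooth diffeomorphisms. The flow and its derivatives depend continuously on $(s,t,\W)$, locally uniformly in space, and
\begin{equation}\label{RDE}
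\|\phi_{s,t}-\mathrm{id}\|_{C^k}\le C_k\|\W\|_{s,t}\qquad\text{if }\|\W\|_{s,t}\le1,
\end{equation}
where $C_k$ depends only on $k$, $\mathfrak p$, the dimensions and the bounds on the fields \cite[Chapters 10, 11]{FV}.

Write $a=(x,z)\in\R^{N+1}$, where $z$ stands for the value of $u$, and consider covectors $(p,-\pi)$ with $\pi>0$. The characteristics of $\widehat H^i=\pi H^i(x,z,p/\pi)$ solve
\begin{equation}\label{CH}
\begin{aligned}
dx&=-\nabla_pH^i\circ dW^i, & dz&=(H^i-q\cdot\nabla_pH^i)\circ dW^i,\\
dp&=\pi\nabla_xH^i\circ dW^i, & d\pi&=-\pi\,\partial_uH^i\circ dW^i,
\end{aligned}
\end{equation}
where we sum over $i$ and the coefficients are evaluated at $(x,z,q)$, $q=p/\pi$. Since $\widehat H^i$ is homogeneous of degree one, the local flow of (\ref{CH}) commutes with dilations of $(p,\pi)$ and preserves the form
\begin{equation}\label{LIOU}
p\cdot dx-\pi\,dz .
\end{equation}
This is classical for smooth paths, and it passes to the limit.

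\begin{lem}\label{FLOW}
There are $c,C>0$ with the following property. Let $\Lambda\ge1$ and $\|\W\|_{s,t}\le\delta\le c$. In the variables $(x,z,p/\Lambda,\pi)$ write the flow of (\ref{CH}) from $s$ to $t$ as $\mathrm{id}+R$. Let $R'$ consist of the components $x$, $p/\Lambda$ of $R$, and $R''$ of the components $z$, $\pi$. Then, at every point with $\jp p=\Lambda$ and $\pi=1$,
\[
|R|+|DR|+|D^2R|\le C\delta,\qquad |\partial_zR'|+|D\partial_zR'|\le C\delta/\Lambda .
\]
\end{lem}

\begin{proof}
On $\{\Lambda/4<\jp p<4\Lambda,\ 1/4<\pi<4\}$ the fields of (\ref{CH}), written in these variables, are bounded with all their derivatives, uniformly in $\Lambda$. This follows from $(\mathbf H_2)$ and the identity $\nabla_xH=\nabla_x(H-p\cdot\nabla_pH)+p\cdot\nabla_p\nabla_xH$. After a cut-off, (\ref{RDE}) gives the first estimate.

Next differentiate the components $x$ and $p/\Lambda$ of the fields with respect to $z$ or $\pi$. Up to signs and powers of $\pi$ we get
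\[
\nabla_p\partial_uH,\quad \nabla_p(H-p\cdot\nabla_pH),\quad \Lambda^{-1}\nabla_x\partial_uH,\quad \Lambda^{-1}\nabla_x(H-p\cdot\nabla_pH).
\]
These are $O(1/\Lambda)$ with all their derivatives. Hence $(\Lambda\partial_zR',\partial_zR'')$ starts from zero and solves an affine equation whose coefficients are bounded with all their derivatives, uniformly in $\Lambda$. Apply (\ref{RDE}), after a cut-off, to the system enlarged by this equation.
\end{proof}

\section{Comparison Principle and Existence}\label{COMP}

We first define test functions and solutions. Let $\varphi$ be smooth near a point of $\R^{N+1}$, with $\partial_z\varphi<0$. Let $a(t)$ be the position at time $t$ of the characteristic which starts from $(a,\nabla\varphi(a))$ at time $t_0$. For $t$ near $t_0$ the formula
\[
\Phi(a(t),t)=\varphi(a)
\]
defines locally a function $\Phi$, smooth in space, whose space derivatives are continuous in $t$. We call $\Phi$ a \emph{test function}. By the invariance of (\ref{LIOU}), $\nabla\Phi(a(t),t)$ is the covector of the characteristic. This has the following consequence.

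\begin{description}
\item[(T)] If two test functions have the same gradient at a point, then along the characteristic through that point their gradients remain equal and their values remain constant.
\end{description}

A \emph{doubled test function} $\rho(a,b,t)$ is defined in the same way: it is constant when $a$ and $b$ follow the characteristics from $(a,\nabla_a\rho)$ and $(b,-\nabla_b\rho)$. These two gradients are again the transported covectors.

For a symmetric matrix $X$ of order $N+1$ put
\[
\widehat F(a,t,(p,-\pi),X)=\pi F(x,t,z,q,X_q/\pi),\qquad q=p/\pi,\quad X_q[e]=X[(e,q\cdot e)].
\]
A \emph{past} minimum or maximum at time $t_0>0$ is a local one relative to the times $t\le t_0$.

\begin{Def}\label{SOL}
A bounded upper semicontinuous function $u$ is a \emph{subsolution} of (\ref{E}) if
\[
\lambda\le\widehat F(a_0,t_0,\nabla\Phi(a_0,t_0),\nabla^2\Phi(a_0,t_0))
\]
whenever $\Phi$ is a test function, $\lambda\in\R$, and $\Phi+\lambda t$ has a past minimum at $(a_0,t_0)$ on the set $\{z\le u(x,t)\}$. A bounded lower semicontinuous function $v$ is a \emph{supersolution} if the opposite inequality holds at past maxima on $\{z\ge v(x,t)\}$. A \emph{solution} is a function with both properties.
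\end{Def}

The level sets of $\Phi$ are the graphs of the local smooth solutions $\phi$ of (\ref{E}) with $F=0$. If the $H^i$ do not depend on $u$, the choice $\Phi=\phi(x,t)-z$ gives the condition of Lions and Souganidis. For the use of past extrema see \cite[Section 3]{Se}.

\begin{Def}\label{MOD}
A \emph{regular modulus} is a continuous concave function $\omega$ on $[0,\infty)$, with $\omega(0)=0$ and $\omega>0$ elsewhere, such that $\omega(r)/r^\gamma$ is nondecreasing for some $\gamma>0$.
\end{Def}

Our main result is the following.

\begin{teo}\label{CP}
Assume $(\mathbf H_1)$--$(\mathbf H_3)$. Let $|u_0(x)-u_0(y)|\le\omega(|x-y|)$, where $\omega$ is a regular modulus and
\begin{equation}\label{OSG}
\int_0^1\Big(\frac r{\omega(r)}\Big)^{\nu}\,\frac{dr}r=+\infty .
\end{equation}
\begin{description}
\item[$(i)$] If $\underline u$ is a subsolution, $\overline u$ is a supersolution and $\underline u(\cdot,0)\le u_0\le\overline u(\cdot,0)$, then $\underline u\le\overline u$ in $\R^N\times[0,T]$.
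\item[$(ii)$] There is a unique solution $u$ with $u(\cdot,0)=u_0$. It has modulus $C\omega$ in $x$, for some constant $C$.
\item[$(iii)$] If smooth paths $W^j$ converge to $\W$, and continuous data $u_0^j$ converge uniformly to $u_0$, then the corresponding ordinary solutions converge uniformly to $u$.
\end{description}
\end{teo}

\begin{oss}
Lipschitz data satisfy (\ref{OSG}) for every $\nu$. A regular modulus equal to $r|\log r|^\beta$ near zero satisfies it if and only if $\beta\nu\le1$.
\end{oss}

The proof needs some preparation, and we start with the change of the unknown. Given $R_0>0$, let $I$ be smooth and affine on each component of $\{|v|\geq2\}$, with $I'>0$, $I(0)=0$ and $I'(v)=2R_0e^{-v^2/2}$ on $[-1,1]$. If $|u|\le R_0$, then $v=I^{-1}(u)$ takes values in $[-1,1]$. The new equation has the Hamiltonians $\widetilde H^i=H^i(x,I,I'p)/I'$ and the operator
\begin{equation}\label{FT}
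\widetilde F=\inf\sup\Big\{\operatorname{tr}(\sigma\sigma^\top X)+\frac{I''}{I'}|\sigma^\top p|^2+\mu\cdot p+\widetilde f\Big\},\qquad \frac{I''(v)}{I'(v)}=-v\ \text{ on }[-1,1].
\end{equation}
Here $\widetilde f=f(x,t,I)/I'$ is bounded and Lipschitz. The $\widetilde H^i$ satisfy $(\mathbf H_2)$, because
\[
\nabla_p\widetilde H=\nabla_pH,\qquad \widetilde H-p\cdot\nabla_p\widetilde H=\frac{G}{I'},\qquad \partial_v\widetilde H=\partial_uH-\frac{I''}{I'^2}\,G,
\]
where $G=H-p\cdot\nabla_pH$, and $G$ and the derivatives of $H$ are evaluated at $(x,I,I'p)$. The cotangent lift of $(x,v)\mapsto(x,I(v))$ conjugates the two systems of characteristics. So test functions, subsolutions and supersolutions correspond. We call the new equation the \emph{transformed equation}. The next two lemmas hold for both equations.

\begin{lem}\label{BASIC}
The following statements, and the symmetric ones for supersolutions, hold.
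\begin{description}
\item[$(i)$] If $W$ is smooth, an ordinary solution is a subsolution.
\item[$(ii)$] A uniform limit of continuous subsolutions driven by $\W^j\to\W$ is a subsolution driven by $\W$.
\item[$(iii)$] If $\chi$ is smooth and periodic, there are $c_\chi,C_\chi>0$, depending on $\chi$ only through $\|\chi\|_{C^3}$ and not on $\W$, such that every subsolution satisfies
\[
\max(u(\cdot,t)-\chi)\le\max(u(\cdot,s)-\chi)+C_\chi(\|\W\|_{s,t}+t-s)\quad\text{if }\|\W\|_{s,t}\le c_\chi .
\]
\end{description}
\end{lem}

\begin{proof}
$(i)$ Here $\partial_t\Phi=\sum\widehat H^i(a,\nabla\Phi)\dot W^i$. The level set of $\Phi+\lambda t$ through the minimum point is the graph of a smooth $\phi$ which touches $u$ from above for $t\le t_0$. If $\nabla\Phi=(p,-\pi)$, then $\nabla\phi=q$, $\pi\nabla^2\phi=(\nabla^2\Phi)_q$ and $\pi\partial_t\phi=\partial_t\Phi+\lambda$. The ordinary viscosity inequality, which holds also at past maxima, gives the claim.

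$(ii)$ Let $\Phi+\lambda t$ have a past minimum at $(a_0,t_0)$. Let $\Phi^\e$ be the test function equal to $\Phi+\e|a-a_0|^2$ at time $t_0$. Near $(a_0,t_0)$ the difference $\Phi^\e-\Phi$ is convex in $a$, and by (T) it has a critical point with value zero. So it is nonnegative, and $\Phi^\e+(\lambda-\e)t$ has a strict past minimum. The test functions driven by $\W^j$ with the same values at $t_0$ converge to $\Phi^\e$ with their space derivatives. They therefore give past minima for the approximating subsolutions, at points which tend to $(a_0,t_0)$. Let $j\to\infty$ and then $\e\to0$.

$(iii)$ Take $\varphi=\chi(x)-z$ at time $s$. By Lemma \ref{FLOW}, the map $a\mapsto a(t)$ is within $C_\chi\|\W\|_{s,t}$ of the identity in $C^2$. So $\Phi$ is globally defined and periodic, $|\Phi-\varphi|\le C_\chi\|\W\|_{s,t}$, and $|\widehat F|\le C_\chi$ along $\Phi$. For $\lambda=C_\chi+1$, the minimum of $\Phi(a,t')+\lambda t'$ over $\{z\le u(x,t'),\ s\le t'\le t\}$ must then be attained at $t'=s$.
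\end{proof}

In $(iii)$ take $\chi\ge0$, vanishing at $x_0$ and large outside small balls around $x_0+\mathbb Z^N$. It follows that for every $r>0$
\begin{equation}\label{JUMP}
u(x_0,t)\le\max_{|x-x_0|\le r}u(x,s)+r\qquad\text{if $t-s\geq 0$ is small enough.}
\end{equation}
The smallness required depends only on $r$, $\sup|u|$, the coefficients and a modulus of continuity for $\|\W\|_{s,t}$.

For a subsolution $u$ and a supersolution $v$ we set
\[
\A_t=\{a=(x,z):z\le u(x,t)\},\qquad \B_t=\{b=(y,z'):z'\ge v(y,t)\}.
\]

\begin{lem}\label{SUMS}
Let $\rho$ be a doubled test function, and let $\rho+\lambda t$ have a past minimum at $(a_0,b_0,t_0)$ on $\{a\in\A_t,\ b\in\B_t\}$. Put $P=\nabla_a\rho$, $Q=-\nabla_b\rho$, $S=\nabla^2\rho$ at this point. For every $\eta>0$ there are symmetric matrices $X,Y$ such that
\[
\diag(X,-Y)\le S+\eta\,\mathrm{Id},\qquad \lambda\le\widehat F(a_0,t_0,P,X)-\widehat F(b_0,t_0,Q,Y).
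\]
\end{lem}

\begin{proof}
We may assume $\rho(a_0,b_0,t_0)=0$. Fix $\kappa>\|S\|$. For $\xi,\xi'$ near $0\in\R^{N+1}$, let $\Phi^\xi$ and $\Psi^{\xi'}$ be the test functions equal at time $t_0$ to
\[
P\cdot(a-a_0)+\tfrac\kappa2|a-a_0-\xi|^2,\qquad Q\cdot(b-b_0)-\tfrac\kappa2|b-b_0-\xi'|^2 .
\]
Take small closed balls $D,D'$ centred at $a_0,b_0$. For $(\xi,\xi',t)$ near $(0,0,t_0)$, the function $\rho-\Phi^\xi+\Psi^{\xi'}$ is strictly concave on $D\times D'$ and has an interior critical point. As in (T), this point follows the characteristics, so the maximum value $G(\xi,\xi')$ does not depend on $t$. Computing it at $t_0$ we find
\[
G(0)=0,\qquad \nabla G(0)=0,\qquad \nabla^2G(0)=S_\kappa:=S(\mathrm{Id}-S/\kappa)^{-1}.
\]
For $t\le t_0$, $a\in\A_t\cap D$ and $b\in\B_t\cap D'$ we have
\begin{equation}\label{S1}
-\Phi^\xi(a,t)+\Psi^{\xi'}(b,t)\le G(\xi,\xi')-\rho(a,b,t)\le G(\xi,\xi')+\lambda(t-t_0).
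\end{equation}
For a small $\e_0>0$ and $t\le t_0$ define
\[
U(\xi,t)=\max\Big\{-\e_0,\sup_{\A_t\cap D}(-\Phi^\xi)\Big\},\qquad V(\xi',t)=\min\Big\{\e_0,\inf_{\B_t\cap D'}(-\Psi^{\xi'})\Big\},
\]
and put $U=-\e_0$, $V=\e_0$ for $t>t_0$. Then $U$ and $-V$ are upper semicontinuous. By (\ref{S1}) and strict concavity, $U(0,t_0)=V(0,t_0)=0$, and these values are attained only at $a_0$ and $b_0$. By (\ref{S1}) and semicontinuity, $U-V-G-\lambda t$ has a local maximum at $(0,0,t_0)$.

We fix $\e_0$ so small that, for $(\xi,t)$ near $(0,t_0)$ with $U(\xi,t)>-\e_0$, every maximizer $a$ is interior to $D$, and likewise for $V$. Note also that $a\to a_0$ when $(\xi,t,U(\xi,t))\to(0,t_0,0)$.

Let $(\tau,w,X)$ be a parabolic superjet of $U$ at a point $(\xi,t)$ near $(0,t_0)$. If $U(\xi,t)=-\e_0$, then $\tau=0$. Otherwise let $a$ be a maximizer. We claim that
\begin{equation}\label{S2}
\tau\le\widehat F(a,t,\nabla\Phi^\xi(a,t),X+Z),\qquad Z=(\nabla_a+\nabla_\xi)^2\Phi^\xi(a,t).
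\end{equation}
Let $\chi$ be the quadratic polynomial with value $U(\xi,t)$, gradient $w$ and Hessian $X+\e\,\mathrm{Id}$ at $\xi$. For $(\bar\xi,\bar t)$ near $(\xi,t)$, $\bar t\le t$, and $\bar a\in\A_{\bar t}\cap D$,
\begin{equation}\label{S3}
\Phi^{\bar\xi}(\bar a,\bar t)+\chi(\bar\xi)+(\tau-\e)(\bar t-t)\ge\tfrac\e4|\bar\xi-\xi|^2,
\end{equation}
with equality at $(a,\xi,t)$. Thus $\xi$ is a nondegenerate local minimum point of $\bar\xi\mapsto\Phi^{\bar\xi}(a,t)+\chi(\bar\xi)$. The local minimum value
\[
\theta(\bar a)=\min_{\bar\xi}\{\Phi^{\bar\xi}(\bar a,t)+\chi(\bar\xi)\}
\]
is therefore smooth near $a$, and its gradient is that of the minimizing $\Phi^{\bar\xi}$.

Let $\Theta$ be the test function equal to $\theta$ at time $t$. By (T), at each point near $(a,t)$ we have $\Theta=\Phi^{\bar\xi}+\chi(\bar\xi)$ for some $\bar\xi$ near $\xi$. By (\ref{S3}), $\Theta+(\tau-\e)\bar t$ has a past minimum on $\{z\le u\}$ at $(a,t)$. The choice $\bar\xi=\xi+\bar a-a$ gives $\nabla^2\theta(a)\le X+\e\,\mathrm{Id}+Z$. Definition \ref{SOL} and ellipticity now give (\ref{S2}) as $\e\to0$. The symmetric inequality holds for $V$.

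In particular, the time components of the superjets of $U$ and $-V$ are bounded above when the other components are bounded. This is the hypothesis of the parabolic theorem on sums \cite[Theorem 8.3]{CIL}. That theorem gives $(\tau,0,X)\in\overline{\mathcal P}^{2,+}U(0,t_0)$ and $(\tau',0,Y)\in\overline{\mathcal P}^{2,-}V(0,t_0)$ with
\[
\tau-\tau'=\lambda,\qquad \diag(X,-Y)\le S_\kappa+\kappa^{-1}S_\kappa^2 .
\]
Since $Z=0$ at time $t_0$, (\ref{S2}) yields $\tau\le\widehat F(a_0,t_0,P,X)$ in the limit. Likewise $\tau'\ge\widehat F(b_0,t_0,Q,Y)$. It remains to take $\kappa$ large.
\end{proof}

We now describe the penalizations which will be transported by the noise.

\begin{Def}\label{PROF}
A \emph{profile of order} $M\ge1$ is a continuous function $\psi\ge0$ on $\R^N$, positive away from the origin and smooth on $\Omega=\{\psi>0\}$, such that
\[
\jp{\nabla\psi}\,|\xi|\le5\psi,\qquad \psi\,\|\nabla^2\psi\|\le M\jp{\nabla\psi}^2\qquad\text{for }\xi\in\Omega .
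\]
\end{Def}

If $A\ge1$, then $A\psi$ is a profile of order $A^2M$. For $a=(x,z)$ and $b=(y,z')$ with $x-y\in\Omega$, $z>z'$, set
\[
\rho_0(a,b)=\log\psi(x-y)-\log(z-z').
\]

\begin{lem}\label{TRANS}
There are $c,C>0$, independent of $\psi$ and $M$, with the following property. Let $\psi$ be a profile of order $M$ and let $\|\W\|_{s,t}\le\delta\le c/M$. Then the doubled test function $\rho$ equal to $\rho_0$ at time $s$ is defined near $\{|\rho_0|\le1\}$ up to time $t$, and $|\rho-\rho_0|\le C\delta$. At each point of this set,
\[
\nabla_a\rho=\zeta^{-1}(p_a,-\pi_a),\qquad -\nabla_b\rho=\zeta^{-1}(p_b,-\pi_b),
\]
where $(z-z')/\zeta$, $\pi_a$ and $\pi_b$ belong to $[\frac12,2]$, and
\begin{equation}\label{T1}
|p_a-p_b|+|\pi_a-\pi_b|\le C\delta\zeta,\qquad \jp{p_b}\,|x-y|\le C\zeta .
\end{equation}
Suppose also that $z-z'\le2$. Let $e_a,e_b\in\R^N$ satisfy $|e_a|,|e_b|\le1$ and $|e_a-e_b|\le|x-y|$, and put $\beta_a=p_a\cdot e_a/\pi_a$, $\beta_b=p_b\cdot e_b/\pi_b$. Then
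\begin{equation}\label{T2}
|\beta_a-\beta_b|\le C\zeta(1+\delta|\beta_b|),\qquad \nabla^2\rho[(e_a,\beta_a,e_b,\beta_b)]\le C(M+|\beta_b|+\delta\beta_b^2).
\end{equation}
\end{lem}

\begin{proof}
\emph{Step 1: the two characteristics.} For $|h|<2$, parametrize the level $\{\rho_0=h\}$ by $(b_0,\xi)\in\R^{N+1}\times\Omega$, setting
\[
\zeta=e^{-h}\psi(\xi),\qquad a_0=b_0+(\xi,\zeta),\qquad p=e^{-h}\nabla\psi(\xi).
\]
There $\nabla_a\rho_0=-\nabla_b\rho_0=\zeta^{-1}(p,-1)$. By homogeneity it is enough to follow the characteristics from $J_a=(a_0,p,1)$ and $J_b=(b_0,p,1)$. Call their endpoints $(a,p_a,\pi_a)$ and $(b,p_b,\pi_b)$.

Put $\Lambda=\jp p$ and $\ell=\zeta/\Lambda$, so that $|\xi|\le C\ell$. With the notation of Lemma \ref{FLOW}, let $E=R(J_a)-R(J_b)$. Its two parts are
\[
E'=\big(x-y-\xi,\ (p_a-p_b)/\Lambda\big),\qquad E''=(z-z'-\zeta,\ \pi_a-\pi_b).
\]
Integration along the segment from $J_b$ to $J_a$ gives
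\begin{equation}\label{T3}
|E'|\le C\delta\ell,\qquad |E''|\le C\delta\zeta .
\end{equation}
Together with $|R|\le C\delta$, this proves (\ref{T1}) and the bounds which precede it.

The function $\ell_0=\psi/\jp{\nabla\psi}$ is comparable with $\ell$ and satisfies $|\nabla\ell_0|\le1+M$. Hence $\ell_0\le\psi(0)+2M|\xi|$. For small $c$ it follows that
\begin{equation}\label{T4}
|x-y-\xi|\le\tfrac12|\xi|+\psi(0),
\end{equation}
and that $\ell_0\ge\ell_0(\xi)/2$ on the segment from $\xi$ to $x-y$. Since $|\nabla\log\psi|\le1/\ell_0$, we deduce from (\ref{T3}) that
\begin{equation}\label{T5}
|\rho_0(a,b)-h|\le C\delta .
\end{equation}

\emph{Step 2: inversion.} A dot will denote the derivative along a variation $(\dot b_0,\dot\xi)$ with $h$ fixed. The scale $\Lambda$ is kept frozen. Put
\[
\Sigma=|\dot b_0|+M|\dot\xi|/\ell .
\]
By Definition \ref{PROF}, $|\dot\zeta|\le\Lambda|\dot\xi|$ and $|\dot p|/\Lambda\le CM|\dot\xi|/\ell$. Thus $|\dot J_b|\le C\Sigma$ in the scaled variables. From
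\[
\dot E=\big(DR(J_a)-DR(J_b)\big)\dot J_b+DR(J_a)(\dot\xi,\dot\zeta,0,0)
\]
and Lemma \ref{FLOW} we obtain
\begin{equation}\label{T6}
|\dot E'|\le C\delta\ell\Sigma,\qquad|\dot E''|\le C\delta\zeta\Sigma,\qquad|DR(J_b)\dot J_b|\le C\delta\Sigma .
\end{equation}
Therefore $\Sigma\le|\dot b|+M|\dot x-\dot y|/\ell+C\delta M\Sigma$, and for small $c$
\begin{equation}\label{T7}
\Sigma\le2\big(|\dot b|+M|\dot x-\dot y|/\ell\big).
\end{equation}

So $(b_0,\xi)\mapsto(b,x-y)$ is a local diffeomorphism of $\R^{N+1}\times\Omega$ into itself. It is proper, uniformly in time, by (\ref{T4}) and $|b-b_0|\le C\delta$. The number of preimages of a point is then constant in time, and at time $s$ it equals one. Hence the map is a diffeomorphism, and $z$ is a smooth function of $(b,x-y,h)$.

By the invariance of (\ref{LIOU}),
\begin{equation}\label{T8}
(p_a,-\pi_a)\cdot da-(p_b,-\pi_b)\cdot db=p\cdot d\xi-d\zeta=\zeta\,dh .
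\end{equation}
Thus $\partial_hz=-\zeta/\pi_a<0$, and we may solve for $h=\rho(a,b,t)$. By (\ref{T5}), $\rho$ is defined near $\{|\rho_0|\le1\}$ and $|\rho-\rho_0|\le C\delta$. Its gradients are given by (\ref{T8}).

\emph{Step 3: second derivatives.} The variation $\dot a=(e_a,\beta_a)$, $\dot b=(e_b,\beta_b)$ annihilates the left side of (\ref{T8}). So $\dot h=0$ and Step 2 applies. Put $\Upsilon=1+\delta|\beta_b|$. We have $|\dot x-\dot y|\le|x-y|\le C\ell$. Then (\ref{T7}) gives $\Sigma\le C(M+|\beta_b|)$, so $\delta\Sigma\le C\Upsilon$. By (\ref{T6}) we get $|\dot\xi|\le C\ell\Upsilon$, and then
\[
|\dot p_b|\le C\Lambda M\Upsilon,\qquad|\dot\pi_b|\le C\Upsilon,\qquad
|\dot p_a-\dot p_b|+|\dot\pi_a-\dot\pi_b|+|\beta_a-\beta_b|\le C\zeta\Upsilon .
\]
Here we used that $\beta_a-\beta_b$ is $\dot\zeta$ plus a component of $\dot E''$. As $\zeta\le4$, we also have $|\beta_a|\le C(1+|\beta_b|)$.

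Now differentiate the gradients of $\rho$. The derivative of the factor $\zeta^{-1}$ does not contribute, because $\dot h=0$. We find
\[
\zeta\,\nabla^2\rho[(\dot a,\dot b)]=(\dot p_a-\dot p_b)\cdot e_a+\dot p_b\cdot(e_a-e_b)-(\dot\pi_a-\dot\pi_b)\beta_a-\dot\pi_b(\beta_a-\beta_b).
\]
The right side is at most $C\zeta\Upsilon(M+|\beta_b|)$. Since $\delta M\le1$, this proves (\ref{T2}).
\end{proof}

The term $\delta\beta_b^2$ in (\ref{T2}) is the quadratic error mentioned in the Introduction. We now absorb it.

\begin{prop}\label{STEP}
There are $c_*\in(0,1]$ and $C_*$, depending only on $\mathfrak p$ and on the coefficients of the transformed equation, with the following property. Let $u,v$ be a subsolution and a supersolution of that equation, with values in $[-1,1]$, and let $\psi$ be a profile of order $M$. If $\psi(0)=0$, assume also that $u=v$ is Lipschitz in $x$ and that $\psi(\xi)/|\xi|\to\infty$ as $\xi\to0$. Suppose that
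\[
u(x,s)-v(y,s)\le\psi(x-y)\ \text{ for all }x,y,\qquad\|\W\|_{s,t}\le\delta\le c_*/M,\qquad t-s\le c_*/M .
\]
Then $u(x,t)-v(y,t)\le e^{C_*(\delta+M(t-s))}\psi(x-y)$ for all $x,y$.
\end{prop}

\begin{proof}
Let
\[
\mathcal M(t')=\sup_{x-y\in\Omega}\frac{(u(x,t')-v(y,t'))^+}{\psi(x-y)} .
\]
If $\psi(0)=0$, this function is continuous. Otherwise it is upper semicontinuous, and $\mathcal M(t')\le\liminf_{t''\uparrow t'}\mathcal M(t'')$ by (\ref{JUMP}) and its analogue for $v$. Let $t_1$ be the first time in $[s,t]$ at which $\mathcal M\ge e^{1/2}$, or $t_1=t$ if there is none. In both cases $\mathcal M\le e^{1/2}$ on $[s,t_1]$. The set
\[
\mathcal C=\{(a,b,t'):\ s\le t'\le t_1,\ a\in\A_{t'},\ b\in\B_{t'},\ x-y\in\Omega,\ z-z'\ge e^{-1/2}\psi(x-y)\}
\]
is compact modulo periods. On it $|\rho_0|\le\frac12$ and $-1\le z'<z\le1$.

Let $\rho$ be given by Lemma \ref{TRANS}, let $\lambda>0$, and suppose that $\rho+\lambda(t'-s)$ has a negative minimum on $\mathcal C$. At the minimum point $t'>s$ and $\rho_0\le C\delta<\frac12$. So Lemma \ref{SUMS} applies there.

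Fix the two indices in (\ref{FT}). Let $e_a,e_b$ be corresponding columns of $\sigma(x,t')$ and $\sigma(y,t')$, and define $\beta_a,\beta_b$ as in Lemma \ref{TRANS}. After division by a constant these vectors satisfy the assumptions of that lemma, so (\ref{T2}) holds. We evaluate the matrix inequality of Lemma \ref{SUMS} on $(e_a,\beta_a,e_b,\beta_b)$ and let $\eta\to0$. This bounds $\lambda$ by the supremum, over the indices, of
\begin{multline*}
\sum_{\text{columns}}\Big\{\nabla^2\rho[(e_a,\beta_a,e_b,\beta_b)]+\frac{\pi_bz'\beta_b^2-\pi_az\beta_a^2}{\zeta}\Big\}\\
+\frac{\mu(x,t')\cdot p_a-\mu(y,t')\cdot p_b+\pi_a\widetilde f(x,t',z)-\pi_b\widetilde f(y,t',z')}\zeta .
\end{multline*}
The last fraction is at most $C$, by (\ref{T1}). The term created by the change of the unknown satisfies
\begin{align*}
\pi_bz'\beta_b^2-\pi_az\beta_a^2&=-\pi_b(z-z')\beta_b^2+(\pi_b-\pi_a)z\beta_b^2+\pi_az(\beta_b^2-\beta_a^2)\\
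&\le-\tfrac14\zeta\beta_b^2+C\zeta(1+|\beta_b|+\delta\beta_b^2).
\end{align*}
Each expression in braces is therefore at most
\[
-\tfrac14\beta_b^2+C(M+|\beta_b|+\delta\beta_b^2).
\]
When $C\delta\le\frac18$, this is bounded by a constant times $M$. Hence $\lambda\le C_1M$.

For $\lambda=2C_1M$ we conclude that $\rho+\lambda(t'-s)\ge0$ on $\mathcal C$. Thus $\mathcal M\le e^{C\delta+\lambda(t-s)}$ on $[s,t_1]$. For small $c_*$ this bound is less than $e^{1/2}$, so $t_1=t$.
\end{proof}

We apply the proposition to two profiles. The first has an order which does not depend on the slope. It propagates any regular modulus, without (\ref{OSG}).

\begin{cor}\label{COMPACT}
Let $\omega$ be a regular modulus and let smooth paths $W^j$ converge to $\W$. Consider the ordinary solutions of (\ref{E}) driven by the $W^j$, from uniformly bounded Lipschitz data with modulus $\omega$. They form a bounded equicontinuous family, with modulus $C\omega$ in $x$.
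\end{cor}

\begin{proof}
We have $\sup_j\|\W^j\|_{s,t}\to0$ as $t-s\to0$. Lemma \ref{BASIC}$(iii)$ with $\chi=0$ then gives a uniform bound $R_0$, and we pass to the transformed equation.

Let $\varrho\ge0$ be smooth, supported in $[0,1]$ and of integral one. Put $\bar\omega(r)=\int\omega(re^{\tau})\varrho(\tau)\,d\tau$. Then
\[
\omega\le\bar\omega\le3\omega,\qquad\gamma\bar\omega\le r\bar\omega'\le\bar\omega,\qquad r^2|\bar\omega''|\le C\bar\omega .
\]
For $A\ge1$ and $\eta>0$ let $\psi=A(\bar\omega(|\xi|)+|\xi|)+\eta|\xi|^{1/2}$. It satisfies $|\xi|\le\psi$, $c\psi\le|\xi||\nabla\psi|\le\psi$ and $|\xi|^2\|\nabla^2\psi\|\le C\psi$. So it is a profile whose order depends only on $\gamma$.

Choose $A$ so large that the hypothesis of Proposition \ref{STEP} holds at time $0$. Apply the proposition on consecutive intervals, whose number is independent of $j$, $\eta$ and the datum. Letting $\eta\to0$ gives the modulus $C\omega$. Equicontinuity in time follows from (\ref{JUMP}) and its analogue for supersolutions.
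\end{proof}

The second profile is positive at the origin, and its order is proportional to the slope.

\begin{cor}\label{GAP}
There are $c,C>0$ with the following property. Let $u,v$ be a subsolution and a supersolution of the transformed equation, with values in $[-1,1]$. If $\theta>0$, $L\ge1$ and
\[
u(x,s)-v(y,s)\le\theta+L|x-y|\qquad\text{for all }x,y,
\]
then $u\le v+C\theta$ for $s\le t\le \min(T,s+cL^{-\nu})$.
\end{cor}

\begin{proof}
Let $h$ be the even solution of
\[
h''=\frac L\theta(1+h'^2)\Big(1-\frac{h'^2}{L^2}\Big),\qquad h(0)=\theta,\quad h'(0)=0 .
\]
For $r\ge0$ we have $0\le h'<L$. As long as $h'\le L/2$, $(\arctan h')'\ge3L/(4\theta)$. So $h'\ge L/2$ for $r\ge3\theta/L$, and consequently
\[
Lr\le3h,\qquad h\le\theta+Lr\le4h,\qquad\jp{h'}\,r\le5h .
\]
For $r\ge3\theta/L$ the function $1-h'/L$ decays at a rate at least $(1+L^2/4)/\theta\ge L/\theta$. Hence $1-h'/L\le e^{3-Lr/\theta}$ for all $r\geq0$, which gives $hh''\le CL\jp{h'}^2$. Moreover $h'/\jp{h'}^2\le\arctan h'\le Lr/\theta$, so that $hh'/r\le2L\jp{h'}^2$. Therefore $\psi=4h(|\xi|)$ is a profile of order $C_0L$, with $C_0$ absolute.

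Put $A=e^{C_*(K+1)}$, $M=A^2C_0L$ and $\delta=c_*/M$. The multiples of $\psi$ by factors in $[1,A]$ are profiles of order $M$. Let $t-s\le\delta^\nu$. Divide $[s,t]$ as in $(\mathbf H_3)$ and apply Proposition \ref{STEP} on each piece. The accumulated factor never exceeds $e^{C_*(K+M\delta^\nu)}\le A$. Taking $x=y$ we get $u-v\le4A\theta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{CP}]
Take smooth paths converging to $\W$, and mollifications of $u_0$ as data. By Corollary \ref{COMPACT} and Lemma \ref{BASIC}, a subsequence of the ordinary solutions converges uniformly to a solution $u$, with datum $u_0$ and modulus $C\omega$.

We show that $\underline u\le u$; the inequality $u\le\overline u$ is symmetric. Change the unknown with $R_0$ larger than $|u|$ and $|\underline u|$, and keep the same names. Set
\[
\vartheta(t)=\max_x\,(\underline u(x,t)-u(x,t))^+ .
\]
Suppose that $\vartheta(s)\le\omega(r)$ for some $r\in(0,1]$. By the concavity of $\omega$,
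\[
\underline u(x,s)-u(y,s)\le C\omega(r)+C\frac{\omega(r)}r|x-y|,
\]
and we may take $C\omega(1)\ge1$. Corollary \ref{GAP} gives $\vartheta\le C_2\omega(r)$, with $C_2\ge2$, for a time $c(r/\omega(r))^\nu$. If $Q=C_2^{1/\gamma}$, then $C_2\omega(r)\le\omega(Qr)$. We have proved that
\begin{equation}\label{ITER}
\vartheta(s)\le\omega(r)\quad\Longrightarrow\quad\vartheta\le\omega(Qr)\ \text{ on }\big[s,\,s+c\,(r/\omega(r))^\nu\big]\cap[0,T].
\end{equation}

Let $r_k=Q^{-k}$. Since $\vartheta(0)=0$, we may start from any $r_n$ and use (\ref{ITER}) for $r_n,r_{n-1},\dots,r_{l+1}$. Thus $\vartheta\le\omega(r_l)$ up to the time
\[
\min\Big\{T,\ c\sum_{k=l+1}^n\Big(\frac{r_k}{\omega(r_k)}\Big)^\nu\Big\}.
\]
The function $r/\omega(r)$ is nondecreasing, so the series diverges by (\ref{OSG}). Letting $n\to\infty$ and then $l\to\infty$, we obtain $\vartheta\equiv0$. This proves $(i)$ and $(ii)$.

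For $(iii)$, enclose $u_0^j$ between $\tilde u_0^j-\e_j$ and $\tilde u_0^j+\e_j$, where $\tilde u_0^j\to u_0$ are mollifications of $u_0$ and $\e_j\to0$. By Corollary \ref{COMPACT}, Lemma \ref{BASIC} and uniqueness, the ordinary solutions from both bounds converge to $u$. Ordinary comparison concludes the proof.
\end{proof}

\begin{example}
Assumption $(\mathbf H_2)$ holds for $H=\alpha(x)\jp p+\beta(x)\cdot p+h(x,u,p)$, with $\alpha,\beta$ smooth and periodic and $h$ of order zero. In particular the theorem applies to
\[
du=\epsilon\Delta u\,dt+\sqrt{1+|\nabla u|^2}\circ dW^1+\sin u\circ dW^2,\qquad\epsilon\ge0 .
\]
Each of the two noise terms alone is of a type treated in \cite{LS4} or \cite{LS3}. Those results do not cover the two together.
\end{example}

\section{Application to Brownian Noise}\label{APPL}

Let $B$ be a Brownian motion in $\R^m$ and $\mathbf B$ its Stratonovich lift. Almost surely $\mathbf B$ is a geometric $\mathfrak p$-rough path, for $2<\mathfrak p<3$ \cite[Chapter 13]{FV}. Its H\"older continuity gives $(\mathbf H_3)$ only for $\nu>1$, so the endpoint needs an argument.

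\begin{teo}\label{BROWN}
Assume $(\mathbf H_1)$ and $(\mathbf H_2)$. Almost surely, the conclusions of Theorem \ref{CP} hold with $\W=\mathbf B$ for every datum which has a regular modulus $\omega$ such that
\[
\int_0^1\frac{dr}{\omega(r)}=+\infty .
\]
For a deterministic datum the solution is adapted to the filtration of $B$.
\end{teo}

\begin{proof}
We verify $(\mathbf H_3)$ with $\nu=1$. The time $\tau=\inf\{t:\|\mathbf B\|_{0,t}=1\}$ is almost surely positive. So $\mathbb Ee^{-\kappa\tau}\le e^{-1}$ for some $\kappa>0$.

Starting from a deterministic time, form consecutive intervals on each of which the norm of $\mathbf B$ equals $\delta$. By the strong Markov property and scaling, their lengths are independent copies of $\delta^2\tau$. Let $n=\lceil(3\kappa+1)/\delta\rceil$. The probability that the first $n$ intervals have total length less than $3\delta$ is at most $e^{3\kappa/\delta-n}\le e^{-1/\delta}$.

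These bounds are summable over $\delta=2^{-k}$ and over the starting times in $\delta\mathbb Z\cap[0,T]$. Every interval of length at most $2\delta$ lies in an interval of length $3\delta$ which starts at such a time. The Borel--Cantelli lemma gives $(\mathbf H_3)$ for all small $\delta$, and hence for all $\delta\le1$ with a random $K$.

Finally, apply Theorem \ref{CP}$(iii)$ on $[0,t]$ to approximations built from the path on $[0,t]$. This shows that the solution is adapted.
\end{proof}

We now show that the integral condition cannot be weakened. Let $N=m=1$. Fix $g\in C_c^\infty(\R)$ and an even $k\in C_c^\infty((-3,3))$ such that
\[
g(z)=z(1-z)\ \text{ on }[0,1],\qquad k(0)=0,\qquad k=1\ \text{ on }[\tfrac34,\tfrac54],\qquad k=-1\ \text{ on }[\tfrac32,\tfrac52].
\]
The equation
\begin{equation}\label{EX}
du=g(u)\,k(u_x)\circ dB
\end{equation}
satisfies $(\mathbf H_1)$ and $(\mathbf H_2)$.

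\begin{teo}\label{NON}
Let $\omega$ be a regular modulus with $\int_0^1dr/\omega(r)<\infty$. There is a deterministic periodic datum $u_0$, with modulus $C\omega$, from which (\ref{EX}) has, almost surely, infinitely many solutions. They are adapted, and each has a multiple of $\omega$ as modulus in $x$. Moreover, given smooth paths $W^j\to\mathbf B$, two of these solutions are uniform limits of ordinary solutions driven by $W^j$, whose data converge uniformly to $u_0$.
\end{teo}

\begin{proof}
Put $\omega_1(r)=\omega(r)+4r$ and $w=\omega_1^{-1}$. Then $w(D)\le D/4$. Since the integral converges, $\omega(r)/r\to\infty$ as $r\to0$, so $w(D)/D\to0$ as $D\to0$. By Fubini's theorem,
\begin{equation}\label{FIN}
\int_0^1\frac{w(D)}{D^2}\,dD\le\int_0^{w(1)}\frac{dr}{\omega_1(r)}<\infty .
\end{equation}
Let $u_0(x)=(1-\omega_1(|x|))^+$ for $|x|\le\frac12$, extended periodically. It has modulus $C\omega$, a cusp of height $1$ at the origin, and it vanishes near $\pm\frac12$.

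\emph{Step 1: the stationary solution.} Where $u_0\in\{0,1\}$ we have $g(u_0)=0$. At the other points, every smooth function touching $u_0$ has slope at least $4$ in absolute value, and there $k$ vanishes. So $u_0$ is an ordinary solution for every smooth path. By Lemma \ref{BASIC} it is a solution of (\ref{EX}).

\emph{Step 2: a second solution.} The datum $\min(u_0,1-\e)$ is Lipschitz and has modulus $C\omega$, uniformly in $\e$. Let $u^\e$ be its solution, given by Theorem \ref{BROWN}. It is a limit of ordinary solutions, so it inherits the inequalities given by ordinary comparison. In particular $0\le u^\e\le u_0$, and $u^\e$ increases as $\e\downarrow0$. Constants are solutions because $k(0)=0$, so $\max u^\e(\cdot,t)$ is nonincreasing.

By Corollary \ref{COMPACT} and Lemma \ref{BASIC}, $u^\e$ converges uniformly to an adapted solution $u$, with datum $u_0$ and modulus $C\omega$. Letting $\e_j\to0$ slowly, we see that $u$ is also a limit of ordinary solutions driven by $W^j$. We shall prove that, almost surely,
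\begin{equation}\label{FALL}
\max u(\cdot,t)<1\qquad\text{for every }t>0 .
\end{equation}

\emph{Step 3: every oscillation of $B$ lowers the maximum.} Let $r=w(D)$ and $h=12r/D$, where $D>0$ is so small that $h<\frac15$ and $D\le\frac14$. Let $t$ be the first time after $s$ at which $|B_t-B_s|=h$. We claim that
\begin{equation}\label{ERODE}
\max u^\e(\cdot,s)\le1-D\quad\Longrightarrow\quad\max u^\e(\cdot,t)\le1-D-r .
\end{equation}
For $l=1,2$ define
\[
\phi_l^\pm(x)=\min\big\{1,\ (1-D+l(r\pm x))^+\big\}.
\]
We have $u_0(\pm r)=1-D$, and $u_0$ decreases in $|x|$ with slope at least $4$ until it vanishes. Hence $u^\e(\cdot,s)\le\min(1-D,u_0)\le\phi_l^\pm$ on $[-\frac12,\frac12]$.

Let $\mathcal G_\tau$ be the flow of $\dot z=g(z)$. On $[0,1]$ its derivative lies in $[\frac34,\frac54]$ for $|\tau|\le\frac15$, since $|g'|\le1$ there. For a smooth path $W$ consider
\[
(x,t')\mapsto\mathcal G_{k(l)(W_{t'}-W_s)}\big(\phi_l^\pm(x)\big).
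\]
This function is an ordinary solution as long as $|W_{t'}-W_s|$ stays below $\frac15$. Indeed, where $0<\phi^\pm_l<1$ it is smooth, and $k$ takes the value $k(l)$ at its slope. At the other points it is constant in time and $g$ vanishes.

Apply ordinary comparison on $[-\frac12,\frac12]$, at whose endpoints the approximations of $u^\e$ vanish, and pass to the limit. We get
\[
u^\e(x,t)\le\mathcal G_{k(l)(B_t-B_s)}\big(\min(\phi_l^+,\phi_l^-)(x)\big).
\]
Since $k(1)=1$ and $k(2)=-1$, we can choose $l$ so that $k(l)(B_t-B_s)=-h$. Then $\max u^\e(\cdot,t)\le\mathcal G_{-h}(1-D+2r)$.

The function $y(\tau)=1-\mathcal G_{-\tau}(1-D+2r)$ solves $y'=y(1-y)$, with $D/2\le y(0)=D-2r\le\frac14$. On $[0,h]$ it stays below $\frac12$, so $y'\ge D/4$. Hence $y(h)\ge D-2r+3r$, which is (\ref{ERODE}).

\emph{Step 4: the time needed.} Fix a small $d>\e$. Set $D_0=\e$ and $D_{i+1}=D_i+w(D_i)$, and let $n$ be the first index with $D_n\ge d$. Set $s_0=0$, and let $s_{i+1}$ be the first time after $s_i$ at which $|B-B_{s_i}|=12w(D_i)/D_i$. By (\ref{ERODE}), $\max u^\e(\cdot,t)\le1-d$ for $t\ge s_n$.

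Since $w$ increases and $D_{i+1}\le\frac54D_i$,
\[
\mathbb E\,s_n=144\sum_{i<n}\frac{w(D_i)}{D_i^2}(D_{i+1}-D_i)\le225\int_0^{2d}\frac{w(D)}{D^2}\,dD=:J(d).
\]
Therefore $\mathbb P(\max u^\e(\cdot,t)>1-d)\le J(d)/t$. These events increase as $\e\downarrow0$, so the same bound holds for $u$. By (\ref{FIN}), $J(d)\to0$ as $d\to0$. This proves (\ref{FALL}) for rational $t$, and then for all $t$ by monotonicity.

Finally, for each rational $s\in[0,T)$ we may keep $u_0$ up to time $s$ and then start the construction above. The result is a solution, because Definition \ref{SOL} involves only past extrema. Its maximum leaves the value $1$ exactly at time $s$, so these solutions are all different.
\end{proof}

\begin{oss}
If $\omega(r)=r|\log r|^2$ near zero, the datum in Theorem \ref{NON} is H\"older continuous of every exponent less than one. If $\omega(r)=r|\log r|$ near zero, Theorem \ref{BROWN} gives uniqueness.
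\end{oss}

\begin{oss}
Condition (\ref{OSG}) is sharp for every $\nu\ge1$. Let $W$ be a scalar $\alpha$-H\"older path, $\alpha=1/(1+\nu)$, whose oscillation on each interval of length $\tau$ is at least $c\tau^\alpha$. A suitable Weierstrass function is an example. Suppose that the integral in (\ref{OSG}) converges. Steps 1--3 are unchanged, and in Step 4 we have $s_{i+1}-s_i\le C(w(D_i)/D_i)^{1+\nu}$. Hence
\[
s_n\le C\int_0^{2d}\Big(\frac{w(D)}D\Big)^\nu\frac{dD}D\le C\int_0^{w(2d)}\Big(\frac r{\omega(r)}\Big)^\nu\frac{dr}r,
\]
where we used $r\omega_1'\le\omega_1$. The right side tends to zero with $d$, so uniqueness fails again.
\end{oss}

\end{document}
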